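\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newenvironment{pf}{\noindent{\it Proof}\qquad}{\hfill$\square$\bigskip}

\begin{document}

\title{Reversible Markov generators \\ and their diagonalization up to a constant factor \\ in nearly linear time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An orthonormal basis is constructed which diagonalizes an
arbitrary reversible Markov generator on a finite set up to an
absolute constant factor, in the sense of quadratic forms. Every
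basis vector lies exactly in a spectral band whose endpoints have
bounded ratio. The basis is found, and expansions in it are
computed, in nearly linear time.

The construction rests on a structure theorem. On each time scale,
after a suitable family of disjoint metastable wells is split off,
the eigenvalue counting function of what remains grows by a fixed
factor.

It follows that a fast unitary change of variable makes every such
generator comparable to an ultrametric pseudodifferential
operator.
\end{abstract}

\section{Introduction}

This paper is about the diagonalization of operators
\begin{equation}\label{gen}
Lf(x)=\int T(x,y)\bigl(f(x)-f(y)\bigr)\,d\mu(y)
\end{equation}
with a symmetric nonnegative kernel on a finite set $X$. Up to
sign these are the generators of reversible Markov chains, or the
Laplacians of weighted graphs. For an invariant kernel on an
Abelian group, the fast Fourier transform diagonalizes $L$.
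Khrennikov and Kozyrev \cite{KK}, extending the $p$--adic wavelet
theory of \cite{Koz}, showed that no group is needed. If $X$ is
ultrametric and $T(x,y)$ depends only on the smallest ball
containing $x$ and $y$, then $L$ is diagonal in an explicit basis
of ultrametric wavelets; see also \cite{BGPW}. We show that, if a
constant factor is allowed, no ultrametric is needed either.

Let $X$ have $n$ points and let the kernel be nonzero on $m$
pairs. Our main result, Theorem \ref{main}, gives an orthonormal
basis $\psi_1,\dots,\psi_n$ of $L^2(\mu,X)$ and numbers $d_i\ge0$
such that
\begin{equation}\label{equiv}
C^{-1}\sum_i d_i\la f,\psi_i\ra^2\le \la f,Lf\ra\le
C\sum_i d_i\la f,\psi_i\ra^2\qquad\hbox{for all }f,
\end{equation}
where $C$ is an absolute constant. Each $\psi_i$ is a combination
of eigenfunctions with eigenvalues in $[d_i/C,Cd_i]$. For
polynomially bounded weights the basis is found, in implicit form,
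in $m\log^{O(1)}n$ operations. The transform
$f\mapsto(\la f,\psi_i\ra)$ and its inverse then cost
$m\log^{O(1)}(n/\varepsilon)$ operations at precision
$\varepsilon$. The error in (\ref{equiv}) is relative and there
are no exceptional vectors. Thus the slowest modes are resolved as
well as the fastest, which is not the case when the error is
additive or is averaged over the spectrum.

Many substitutes for Fourier analysis on graphs have been
proposed. They include diffusion wavelets \cite{CM}, Haar and
Hadamard type bases on trees \cite{GNC}, \cite{Bur}, and products
of sparse rotations \cite{KTG}, \cite{LGT}. Spectral graph
wavelets \cite{HVG} are fast and localized in frequency, but they
form a redundant frame. The filter banks of \cite{NO} rely on
bipartite structure, and the operator adapted wavelets of
\cite{Owh} on ellipticity. Closest in aim to the present paper is
the work of Li, Jin and Shuman \cite{LJS}, who build a
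nonorthogonal basis of band--limited vectors on any graph. Its
exact version uses a full eigendecomposition, and its fast version
is assessed numerically. Among the algorithms with guarantees for
all graphs, Laplacian solvers \cite{ST}, \cite{KS} give triangular
rather than orthogonal factorizations, and \cite{CKSV}, \cite{BKM}
approximate the eigenvalue distribution on average. To our
knowledge, even the existence of a basis with (\ref{equiv}) and a
nearly linear transform has not been established before.

One motivation comes from the dynamics of disordered systems and
macromolecules, which is modelled by ultrametric diffusion between
the basins of an energy landscape \cite{ABKO}. A general chain
need not consist of basins. Theorem \ref{dich} shows that the part
of the spectrum which is not explained by basins has a definite
rate of growth. This is what makes the diagonalization possible.

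Indeed, smooth spectral filters can be applied quickly, so
redundant frames are easy to obtain. The difficulty is to get
exactly $n$ vectors. Filtered random vectors are well conditioned
only if their number falls short of the dimension of the band by a
fixed proportion, and at a spectral gap there is no such room. In
fact (\ref{equiv}) determines the exact number of eigenvalues
below any gap of ratio greater than $C^2$. For a general symmetric
matrix accessed through matrix--vector products, finding this
number takes of the order of $n$ products; see \cite[Appendix
A]{SW}. We use the positivity of the kernel to show that wherever
room is lacking there are wells, which play the part of the balls
in \cite{KK}. Their indicators supply the missing vectors.

Several tools are borrowed. The spectral embedding and its
isotropy come from work on higher order Cheeger inequalities
\cite{LOT}; see \cite{Li} for the sharp form of these. Sets of
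small outer and large inner conductance were studied in
\cite{OT}, and sampling centres by their squared length in the
embedding was used in \cite{PSZ}. The universality theorem of
\cite{BvH} was applied to nearly square sparse random matrices in
\cite{CDDR}. Lemma \ref{kernel} is a quantitative form of the
classical cancellation argument for stably trivial bundles.

We note the limits of the result. The constants and the power of
the logarithm are large, operations are counted in real
arithmetic, and the $\psi_i$ are not claimed to be localized in
$X$. We do not know whether $C$ can be taken close to $1$.

The paper is organized as follows.

In Section 2 we define fast operators and collect the algorithms
that we cite.

In Section 3 we construct the wells and prove the structure
theorem.

In Section 4 we prove two lemmas on sparse random matrices.

In Section 5 we build, for each time scale, a subspace enclosed
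between two spectral subspaces of $L$.

In Section 6 we find bases in the differences of consecutive
subspaces and prove the main theorem.

In Section 7 we compare the result with ultrametric wavelet
analysis.

\section{Generators and fast operators}

Let $X$ have $n\ge2$ points, all of positive measure. Functions
are real. We write $|\cdot|$ for the norm in $L^2(\mu,X)$ or in
any other Euclidean space, and use the normalized indicators of
points as coordinates. We write $P_U$ for the orthogonal
projection onto $U$, and $s_{\min}$ for the smallest singular
value. For a symmetric operator $A\ge0$, let $E_A(I)$ be the
spectral subspace of an interval $I$, and let
$N_A(t)=\dim E_A[0,t]$.

A {\it generator} is an operator of the form (\ref{gen}). Its {\it
conductances} are $\kappa(x,y)=T(x,y)\mu(x)\mu(y)$, its {\it
edges} are the pairs $x\ne y$ with $\kappa(x,y)>0$, and its
quadratic form is $\sum_{\{x,y\}}\kappa(x,y)(f(x)-f(y))^2$.

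Fix a generator $L$ whose $m$ edges form a connected graph
(otherwise treat the components separately). Choose $\omega\ge2$
so that all $\mu(x)$ and all nonzero conductances lie in
$[\omega^{-1},\omega]$. The kernel of $L$ consists of the
constants, and the other eigenvalues lie in
$[(n\omega)^{-2},(n\omega)^2]$. Put $\ell=\log(n\omega)$.

Arithmetic on real numbers, elementary functions, and uniform or
Gaussian samples have unit cost. {\it Nearly linear} means
$m\ell^{O(1)}$. {\it With high probability} means with failure
probability at most $(n\omega)^{-K}$, for any prescribed constant
$K$. We use only polynomially many such events and assume that all
of them occur. Positive constants $c$, $C$, and those in
$O(\cdot)$, are absolute unless stated otherwise.

\begin{definition}
A linear map $A$ of norm $(n\omega)^{O(1)}$ between spaces of
dimension at most $n$ is fast if we have stored data from which,
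for every $v$ and $0<\varepsilon<1/2$, the vector $Av$ can be
computed with error at most $\varepsilon|v|$ in
$m\log^{O(1)}(n\omega/\varepsilon)$ operations, and the same holds
for $A^*$. The map is stable if $c|v|\le|Av|\le C|v|$ for all $v$.
\end{definition}

Thus a fast map is an exactly defined operator, and only its
evaluation is approximate. All cutoff functions below are fixed,
monotone, take values in $[0,1]$, and are built in the usual way
from $e^{-1/t}$. They belong to the Gevrey class of order $2$.

\begin{lemma}\label{closure}
{\rm(i)} A matrix with $m\ell^{O(1)}$ nonzero entries of size
$(n\omega)^{O(1)}$ is fast. Sums, products, adjoints and blocks of
fast maps are fast.

{\rm(ii)} If $A$ is fast and symmetric, $\|A\|\le C$, and
$\varphi$ is a fixed Gevrey function of order $2$, then
$\varphi(A)$ is fast.

{\rm(iii)} If $A$ is fast and stable, then the isometry
$A(A^*A)^{-1/2}$ is fast. If $A$ and $P_U$ are fast and $A$ is
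stable on $U$, then $P_{AU}$ is fast.
\end{lemma}

\begin{pf}
Part (i) is immediate. In (ii), the Chebyshev coefficients of
$\varphi$ on $[-C,C]$ are $O(e^{-c\sqrt k})$. Hence $\varphi$ is
within $\varepsilon/2$ of a polynomial of degree
$d=O(\log^2(1/\varepsilon))$ with coefficients $e^{O(d)}$.
Evaluate this polynomial, computing each product with $A$ to
precision $\varepsilon e^{-O(d)}$. Part (iii) follows from (ii),
since the spectra of $A^*A$ and $AP_UA^*$ lie in $[c^2,C^2]$ and
$\{0\}\cup[c^2,C^2]$ respectively.
\end{pf}

These rules will be nested only to a bounded depth, so the power
of the logarithm remains an absolute constant. For $q>0$ put
\[
M_q=L(q+L)^{-1}.
\]
All values of $q$ that occur satisfy $|\log q|=O(\ell)$.

\begin{lemma}\label{resolvent}
In nearly linear time and with high probability, one can compute
data that make $M_q$ fast, and a generator $M$ on $(X,\mu)$ with
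$n\ell^{O(1)}$ edges such that
\begin{equation}\label{sparse}
M\le M_q\le1.01\,M .
\end{equation}
\end{lemma}

\begin{pf}
We use two known nearly linear algorithms for the Laplacian matrix
of a connected weighted graph. Both succeed with high probability,
and bounds on expected time become high probability bounds by
restarting. The first \cite[Theorems 1.2 and 3.1]{KS} finds a
Cholesky factorization of nearly linear size lying between $1/2$
and $3/2$ times the Laplacian. With it, linear systems are solved
to relative error $\varepsilon$ in the energy norm in
$O(\log(1/\varepsilon))$ iterations. The second \cite[Section
2.2]{DKPRS} takes any $k$ vertices and finds a Laplacian on them,
with $O(k\ell)$ edges, whose form approximates the Schur
complement within any fixed factor greater than $1$.

Join every $x$ to one new vertex by an edge of conductance
$q\mu(x)$. The first algorithm then makes $(q+L)^{-1}$ fast, and
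with it $M_q=1-q(q+L)^{-1}$. Next, instead join every $x$ to its
own copy by such an edge. The form of the Schur complement on the
copies is
\[
\min_g\bigl(\la g,Lg\ra+q|g-f|^2\bigr)=\la f,M_qf\ra .
\]
The second algorithm gives (\ref{sparse}) after rescaling.
\end{pf}

We also use three standard randomized estimates. Each needs
$O(\ell)$ products with the fast map concerned and holds with high
probability. The power method \cite{KW} finds a norm up to any
fixed relative error. It therefore finds the extreme eigenvalues
of a bounded symmetric operator up to any fixed additive error.
Averaging $|F\xi|^2$ over Gaussian vectors $\xi$ finds $\tr F^*F$
up to any fixed relative error \cite{AT}. A Gaussian projection
into $O(\ell)$ dimensions preserves the norms and mutual distances
of $n$ vectors up to any fixed relative error \cite{JL}. Inexact
products add errors which we make smaller than any prescribed
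power of $(n\omega)^{-1}$.

\section{Construction of the wells}

In this section $M$ is a generator with $0\le M\le1$ and a nearly
linear number of edges, and $\kappa$ denotes its conductances. Put
$\cM(f)=\la f,Mf\ra$. Let $\cM_A(f)$ be the part of this form that
comes from the edges inside $A$, and put $\partial A=\cM(1_A)$.
Since $\partial\{x\}\le\mu(x)$, we have
\begin{equation}\label{lip}
|\partial A-\partial A'|\le\mu(A\triangle A').
\end{equation}

\begin{definition}
Let $\theta=10^{-4}$. A nonempty set $A$ is a well if
$\partial A\le\theta\mu(A)$ and
\[
\int_Af^2d\mu\le10\,\cM_A(f)\qquad\hbox{whenever}\quad\int_Af\,d\mu=0 .
\]
It is a strong well if this holds with $6$ in place of $10$.
\end{definition}

A well is connected by the edges of $M$. The power method gives a
test which accepts all strong wells and accepts only wells. Its
cost is $\ell^{O(1)}$ times the number of points in the set and of
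edges meeting it.

Let $\cA$ be a family of disjoint wells with union $\Omega$. Let
$U_\cA$ be the span of their indicators, and let $H=U_\cA^\perp$.
The space $H$ consists of the functions with zero mean on every
well. The definition gives
\begin{equation}\label{wells}
\cM(u)\le2\theta|u|^2\quad(u\in U_\cA),\qquad
\int_\Omega f^2d\mu\le10\,\cM(f)\quad(f\in H).
\end{equation}
Let $M^\circ$ be the compression of $M$ to $H$, and write
$E^\circ$, $N^\circ$ for its spectral subspaces and counting
function.

Fix a sufficiently small absolute constant $\eta>0$, and put
$\alpha=\eta^4/1000$. Let $\varphi_1$ be a cutoff equal to $1$ up
to $\alpha$ and to $0$ from $2\alpha$ on. Let $\varphi_2$ equal
$1$ up to $0.9$ and $0$ from $0.95$ on. The operators
$F_i=\varphi_i(M^\circ)$, extended by zero to $U_\cA$, are fast.
Put $r=\tr F_1^2$ and $\rho=\tr F_2^2$, so that
\[
N^\circ(\alpha)\le r\le N^\circ(0.9)\le\rho\le N^\circ(0.95).
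\]
We will show that if $\rho$ is close to $r$, then there are many
further wells.

To {\it prune} a set $S$ means to remove, as long as possible, a
point $y$ whose total conductance to the complement of the current
set exceeds $\frac23\mu(y)$. We denote any outcome by $S^-$.

\begin{lemma}\label{prune}
We have $\partial S^-\le\partial S$ and
$\mu(S\setminus S^-)\le3\,\partial S$. If
$\cM(f)\ge\frac56|f|^2$ for all $f$ of zero mean supported in $S$,
then $\cM_{S^-}(f)\ge\frac16|f|^2$ for all $f$ of zero mean
supported in $S^-$.
\end{lemma}

\begin{pf}
Since $\partial\{y\}\le\mu(y)$, removing $y$ lowers $\partial$ by
at least $\mu(y)/3$. This proves the first two claims. For $f$
supported in $S^-$, the edges leaving $S^-$ contribute at most
$\frac23|f|^2$ to $\cM(f)$.
\end{pf}

Take an orthonormal basis $e_i$ of $L^2(\mu,X)$ and define
\[
\Phi(x)=\bigl(F_1e_i(x)\bigr)_{i=1}^n\in\R^n,\qquad
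d\nu=|\Phi|^2d\mu .
\]
Then $\la\Phi(x),\Phi(y)\ra$ is the kernel of $F_1^2$, and
$\nu(X)=r$. For $\Phi(x)\ne0$ and $0<t<1$ put
\[
h_x(y)=\frac{\la\Phi(y),\Phi(x)\ra}{|\Phi(x)|},\qquad
B(x,t)=\{y:\ |\Phi(y)-\Phi(x)|\le t|\Phi(x)|\}.
\]
The function $h_x$ is the image of a unit vector under $F_1$, so
$|h_x|\le1$ and $\cM(h_x)\le2\alpha$. Since
$h_x\ge(1-t)|\Phi(x)|$ on $B(x,t)$, we get
\begin{equation}\label{iso}
|\Phi(x)|^2\mu(B(x,t))\le\frac1{(1-t)^2},\qquad
\nu(B(x,t))\le\frac{(1+t)^2}{(1-t)^2}.
\end{equation}

\begin{lemma}\label{geom}
Suppose that $r>0$ and $\rho\le(1+\alpha)r$. There is a set of
points, called good, of $\nu$--measure at least $3r/4$, with the
following property. For each good $x$ there is a connected set
$A_x\subset B(x,\eta)\setminus\Omega$ with $\nu(A_x)\ge1/2$ such
that, whenever
\[
A_x\subset S\subset B(x,10\eta)\setminus\Omega,
\]
the set $S^-$ is a strong well which meets $A_x$.
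\end{lemma}

\begin{pf}
Let $P$ be the projection onto $E^\circ[0,0.9]$. Then
$P\ge F_1^2$ and $\operatorname{rank}P\le(1+\alpha)r$. By
(\ref{wells}), applied to the coordinates of $\Phi$, we have
$\nu(\Omega)\le20\alpha r$.

1) We apply a nonlinear map to $\Phi$ and show that the result is
still close to the range of $P$. For nonzero $v,v'\in\R^n$ write
$\hat v=v/|v|$ and
\[
d(v,v')^2=|\hat v-\hat v'|^2+\log^2(|v|/|v'|).
\]
The Gaussian kernel is positive definite, so there are unit
vectors $\chi(v)$ in a Hilbert space with
$\la\chi(v),\chi(v')\ra=e^{-d(v,v')^2/2}$. In particular
$|\chi(v)-\chi(v')|\le d(v,v')$. Put $\Psi(v)=v\otimes\chi(v)$ and
$\Psi(0)=0$. If $0<|v'|\le|v|$, then
\[
|v'|^2d(v,v')^2\le|v||v'|\,|\hat v-\hat v'|^2+(|v|-|v'|)^2=|v-v'|^2 .
\]
Hence $\Psi$ is $2$--Lipschitz, and it preserves norms. The
coordinate functions $g_i$ of $\Psi\circ\Phi$ therefore satisfy
\[
\sum_i|g_i|^2=r,\qquad\sum_i\cM(g_i)\le8\alpha r,\qquad
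\sum_i\int_\Omega g_i^2d\mu\le20\alpha r .
\]
For any $g$ let $u$ be its projection onto $U_\cA$. Then
$|u|^2\le\int_\Omega g^2d\mu$ and
\[
|(1-P)g|^2\le|u|^2+\frac{\cM(g-u)}{0.9}\le|u|^2+\frac{2\cM(g)+2|u|^2}{0.9}.
\]
Thus $\sum_i|Pg_i|^2\ge(1-100\alpha)r$. This sum equals
$\tr(P\Theta)$, where $\Theta$ has kernel $\sum_ig_i(x)g_i(y)$. By
the Cauchy--Schwarz inequality for the Hilbert--Schmidt norm,
\begin{equation}\label{hs}
\|\Theta\|_{HS}^2\ge\frac{(1-100\alpha)^2r^2}{\operatorname{rank}P}\ge(1-201\alpha)r .
\end{equation}

2) We now select the good points. For $\Phi(x)\ne0$ define the
nonnegative numbers
\begin{align*}
\delta_1(x)&=1-\int h_x(y)^2e^{-d(\Phi(x),\Phi(y))^2}d\mu(y),\\
\delta_2(x)&=\int_{B(x,10\eta)}\bigl(P(y,y)-|\Phi(y)|^2+1_\Omega(y)|\Phi(y)|^2\bigr)d\mu(y).
\end{align*}
Points with $\Phi(y)=0$ do not contribute, and $P(y,y)$ is the
diagonal of the kernel of $P$. By (\ref{hs}),
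\[
\int\delta_1d\nu=r-\|\Theta\|_{HS}^2\le201\alpha r .
\]
The integrand in $\delta_2$ is nonnegative, and its integral over
$X$ is at most $21\alpha r$. If $y\in B(x,10\eta)$, then
$x\in B(y,20\eta)$, a set of $\nu$--measure at most $2$ by
(\ref{iso}). Hence $\int\delta_2d\nu\le42\alpha r$. Call $x$ good
if $\delta_1(x)+\delta_2(x)\le\eta^4$. The other points have
$\nu$--measure at most $243\alpha r/\eta^4<r/4$.

3) Fix a good $x$. Put $b=|\Phi(x)|$,
$B=B(x,\eta)\setminus\Omega$ and $B^+=B(x,10\eta)\setminus\Omega$.
If $d(v,v')\le\eta/3$, then $|v'-v|\le\eta|v|$. So outside
$B(x,\eta)$ the exponential in $\delta_1(x)$ is at most
$1-\eta^2/10$. Consequently
\[
|h_x|^2\ge1-\eta^4,\qquad
\int_{X\setminus B(x,\eta)}h_x^2d\mu\le10\eta^2,\qquad
\int_{B(x,\eta)\cap\Omega}h_x^2d\mu\le\eta^4,
\]
where the last bound comes from $\delta_2$. On $B$ the function
$h_x$ differs from $b$ by at most $\eta b$. Together with
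(\ref{iso}) this gives $|h_x-b1_B|\le4\eta$. It follows that
$b^2\mu(B)$ and $b^2\mu(B^+)$ are both $1+O(\eta)$, and that
$b^2\partial B\le4\alpha+32\eta^2$. By (\ref{lip}),
\begin{equation}\label{large}
S\subset B^+,\quad b^2\mu(S)\ge1-O(\eta)\qquad\Longrightarrow\qquad
b^2\partial S=O(\eta).
\end{equation}

Let $u$ be the normalized indicator of $B^+$. It lies in $H$, and
$\cM(u)=O(\eta)$ by (\ref{large}). Hence $|Pu|^2\ge1-O(\eta)$. Let
$f$ be a unit vector of zero mean supported in $B^+$. As $f$ and
$u$ are orthonormal,
\[
|Pf|^2+|Pu|^2\le\int_{B^+}P(y,y)\,d\mu(y)\le\nu(B(x,10\eta))+\eta^4\le1+O(\eta).
\]
Thus $|Pf|^2=O(\eta)$. Since $f\in H$ and $\eta$ is small,
\[
\cM(f)\ge0.9\,(1-|Pf|^2)\ge5/6 .
\]
By Lemma \ref{prune}, for every $S$ as in (\ref{large}) the set
$S^-$ is a strong well with $b^2\mu(S^-)\ge1-O(\eta)$.

Put $A_x=B^-$. This set is connected, and
$\nu(A_x)\ge1-O(\eta)\ge1/2$. If $A_x\subset S\subset B^+$, then
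(\ref{large}) applies to $S$, so $S^-$ is a strong well. It meets
$A_x$, because each of the two sets carries more than half of the
measure of $B^+$.
\end{pf}

\begin{theorem}\label{dich}
Every maximal family of disjoint wells satisfies
\begin{equation}\label{slack}
N^\circ(\alpha)\le(1-\alpha/4)\,\rho\le(1-\alpha/4)\,N^\circ(0.95).
\end{equation}
A family of disjoint wells satisfying (\ref{slack}) can be found
in nearly linear time with high probability.
\end{theorem}

\begin{pf}
Inequality (\ref{slack}) holds if $r<1$, since then
$N^\circ(\alpha)=0$. It also holds if $\rho\ge(1+\alpha/3)r$. In
the remaining case Lemma \ref{geom} gives a well disjoint from
$\Omega$. This proves the first statement.

The algorithm starts from the empty family and works in rounds. A
round begins by estimating $r$ and $\rho$ for the current family.
Either we certify that $r<1$ or $\rho\ge(1+\alpha/3)r$, and stop,
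or we certify that $r\ge1/2$ and $\rho\le(1+\alpha)r$. In the
second case we add wells as follows. The objects $\Phi$, $\nu$ and
$\Omega$ stay fixed during the round.

Apply $F_1$ to $O(\ell)$ Gaussian vectors. After normalization
this gives a Gaussian projection $\tilde\Phi$ of $\Phi$, which
preserves norms and distances within a factor $1\pm\eta$, up to a
negligible additive error. Call $z$ eligible if
$|\tilde\Phi(z)|^2\ge(4n\omega)^{-1}$. For eligible $z$ the set
\[
\tilde B(z)=\{y:\ |\tilde\Phi(y)-\tilde\Phi(z)|\le3\eta|\tilde\Phi(z)|\}
\]
lies between $B(z,2.5\eta)$ and $B(z,4\eta)$. All points of every
$A_x$ are eligible, since $\nu(A_x)\ge1/2$, $\mu(X)\le n\omega$,
and $|\Phi|$ is almost constant on $A_x$.

Declare each eligible $z$ a {\it centre}, independently, with
probability $\mu(z)|\tilde\Phi(z)|^2/2$. This probability lies
between $\nu(z)/3$ and $\nu(z)\le1$. Process the centres one by
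one, skipping those that already lie in a well of the family. For
a centre $z$, remove from $\tilde B(z)$ all wells of the current
family, and let $S$ be the connected component of $z$ in the
remainder. Add $S^-$ to the family if it passes the test for
wells.

The component is found by a search from $z$. Hence the work for
$z$ is at most $\ell^{O(1)}$ times the number of points and edges
meeting $\tilde B(z)$. If $y\in\tilde B(z)$, then
$z\in B(y,8\eta)$. By (\ref{iso}) the expected number of such
centres is at most $2$, so with high probability it is $O(\ell)$
for all $y$. A round therefore takes nearly linear time.

Let $x$ be good, and suppose that $A_x$ contains a centre $z$.
This has probability at least $1-e^{-1/6}>0.15$. Then
\[
A_x\subset\tilde B(z)\subset B(x,10\eta).
\]
If no new well meets $A_x$ when $z$ is processed, then the
component $S$ contains $A_x$. By Lemma \ref{geom}, $S^-$ is
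accepted and meets $A_x$. In either case $A_x$ meets a new well at
the end of the round. On the other hand, a new well with centre
$z'$ can meet $A_x$ only if $x\in B(z',6\eta)$, and this set has
$\nu$--measure at most $2$. So the expected number of new wells is
at least
\[
\tfrac12\cdot0.15\cdot\tfrac34r\ge r/20 .
\]

Consider the integer $\Delta=N_M(1/2)-\#\cA$. It is nonnegative
for every family of disjoint wells, by (\ref{wells}). Intersecting
$E_M[0,1/2]$ with $H$ shows that $\Delta\le N^\circ(1/2)\le\rho$.
In a round which does not stop we have $\rho\le2r$, so the
expected decrease of $\Delta$ is at least $\Delta/40$. In such a
round also $\Delta\ge1$, because a further well exists. Hence the
probability of more than $k$ such rounds is at most $n(39/40)^k$,
and $O(\ell)$ rounds suffice.
\end{pf}

\section{Sparse random matrices}

We use the following theorem of Brailovskaya and van Handel
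\cite[Theorem 2.6]{BvH}. Let $Z=Z_0+\sum_{k\ge1}Z_k$ be a sum of
selfadjoint $d\times d$ matrices, where $Z_0$ is deterministic and
the $Z_k$ are independent, centred and of norm at most $\beta$.
Put
\[
\sigma^2=\|{\bf E}(Z-Z_0)^2\|,\qquad
\sigma_*^2=\sup_{|v|=|w|=1}{\bf E}|\la v,(Z-Z_0)w\ra|^2 .
\]
With probability at least $1-de^{-t}$, the Hausdorff distance
between the spectrum of $Z$ and that of a Gaussian matrix with the
same mean and covariance is at most
\begin{equation}\label{bvh}
C\bigl(\sigma_*t^{1/2}+\beta^{1/3}\sigma^{2/3}t^{2/3}+\beta t\bigr).
\end{equation}

Let $n_1,n_2\le n$ and $n_1n_2\le nh$. We define a random
$n_1\times n_2$ matrix $G=G(n_1,n_2,h)$ with centred uncorrelated
entries of variance $1/h$. The definition involves a large
constant $K$. If $h\le K\ell$, the entries are independent and
Gaussian. Otherwise $G$ is a sum of $N=\lceil Kn\ell^4\rceil$
independent matrices. Each has a single nonzero entry
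$\pm\sqrt{n_1n_2/(hN)}$, whose sign and position are uniformly
random. In both cases $G$ has $n\ell^{O(1)}$ nonzero entries.

\begin{lemma}\label{random}
There is an absolute constant $C_0$ such that for every
$\delta\in(0,1)$ the following holds with suitable $K=K(\delta)$
and $c_\delta>0$. Let $F$ be an $n_1\times n_1$ contraction with
$\rho=\tr F^*F\ge1/2$ and $h/3\le\rho\le3h$. Let
$I:\R^s\to\R^{n_2}$ be an isometry, $s\ge1$, and put $Y=FGI$. Let
$A_\tau=(1-\tau)A_0+\tau A_1$ be deterministic $n_1\times s$
matrices with $\|A_0\|,\|A_1\|\le1/\delta$. Put $s'=s-1$ if
$A_0=A_1$ and $s'=s$ otherwise, and assume that
$s'\le(1-\delta)\rho$. Then with probability at least $0.9$
\[
\|Y\|\le C_0,\qquad s_{\min}(A_\tau+Y)\ge c_\delta\quad(0\le\tau\le1).
\]
\end{lemma}

\begin{pf}
Note that $s\le n_1$ and $s\le3\rho$. First let $G$ be Gaussian,
with $h$ arbitrary. Then $Y=h^{-1/2}F\Gamma$, where $\Gamma$ is a
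standard Gaussian $n_1\times s$ matrix. Chevet's inequality gives
${\bf E}\|F\Gamma\|\le\sqrt\rho+\sqrt s$. So $\|Y\|\le C_0/2$ with
probability at least $0.99$.

Let $\xi$ be a standard Gaussian vector, $v$ any fixed vector, and
$f_i\le1$ the singular values of $F$. For $t>0$,
\[
{\bf E}\,e^{-t|v+F\xi|^2/2}\le\prod_i(1+tf_i^2)^{-1/2}\le(1+t)^{-\rho/2}.
\]
Taking $t=\zeta^{-2}$ we obtain
\begin{equation}\label{ball}
{\bf P}\bigl(|v+F\xi|\le\zeta\sqrt\rho\bigr)\le(\sqrt e\,\zeta)^\rho .
\end{equation}
For $\zeta<1$ the unit sphere of $\R^s$ has a $\zeta$--net with at
most $2s(3/\zeta)^{s-1}$ points \cite[Proposition 2.1]{RV}. If
$A_0\ne A_1$, take also a $\zeta$--net for $\tau$. This gives at
most $2s(3/\zeta)^{s'}$ pairs $(\tau,x)$. If $\|Y\|\le C_0$ and
$s_{\min}(A_\tau+Y)\le\zeta$ for some $\tau$, then
$|(A_\tau+Y)x|\le C_\delta\zeta$ for one of these pairs. By
(\ref{ball}) this has probability at most
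$(C'_\delta\zeta^\delta)^\rho$. That is less than $0.01$ for small
$\zeta=\zeta(\delta)$, which settles the Gaussian case.

Now let $h>K\ell$. We apply (\ref{bvh}) to the matrices
\[
\begin{pmatrix}0&Y\\Y^*&0\end{pmatrix},\qquad
Z_\tau=\begin{pmatrix}1&A_\tau+Y\\(A_\tau+Y)^*&0\end{pmatrix},
\]
with $\tau$ in a finite grid depending only on $\delta$. Here
$\sigma=O(1)$, $\sigma_*=O(h^{-1/2})$ and $\beta\le\sqrt{n/N}$.
Take $t=C_\delta\ell$ and then $K$ large. With probability at
least $0.99$, all these spectra are as close as we wish to their
Gaussian counterparts. The first matrix then gives
$\|Y\|\le C_0$.

Apart from $1$, the eigenvalues of $Z_\tau$ are
$\frac12(1\pm\sqrt{1+4z^2})$, where $z$ runs over the singular
values of $A_\tau+Y$. So the spectrum of $Z_\tau$ is bounded away
from $0$ exactly when $s_{\min}(A_\tau+Y)$ is. The Gaussian case
thus gives a lower bound for $s_{\min}$ on the grid, which does
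not depend on the mesh. If the grid is fine enough, the bound
extends to all $\tau$ with the loss of a factor $2$.
\end{pf}

\begin{lemma}\label{kernel}
Let $D:\R^b\to\R^{b+w}$ be fast and stable, and let $b\le Cw$. In
nearly linear time and with high probability, one can construct a
fast stable map from $\R^w$ onto $\ker D^*$.
\end{lemma}

\begin{pf}
We may assume $b\ge1$. Let $D_0$ be the coordinate inclusion of
$\R^b$, and let $c\le1$ be a lower bound for $s_{\min}(D)$. Put
$t=c/(4C_0)$ and $G=G(b+w,b,b+w)$. Consider the polygonal path
with vertices
\[
D_0,\qquad D_0+tG,\qquad D+tG,\qquad D .
\]
Apply Lemma \ref{random} with identity matrices $F$ and $I$, with
$A_0=D_0/t$, $A_1=D/t$, and with a small absolute $\delta$. With
probability at least $0.9$ the middle segment consists of
uniformly stable maps and $\|G\|\le C_0$. The norm bound makes the
other two segments uniformly stable too. These conclusions can be
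certified, with slightly worse constants, by the power method at a
bounded number of points of the path. We resample $G$ until this
succeeds, which takes $O(\ell)$ trials.

Along the path, the projection onto the orthogonal complement of
the range is fast and depends on the point in a Lipschitz way. So
we can choose a bounded number of these projections
$P_0,\dots,P_k$, starting at $D_0$ and ending at $D$, with
$\|P_{i+1}-P_i\|\le1/2$. The range of $P_0$ is the coordinate
space $\R^w$. On it we have $|P_k\cdots P_1v|\ge2^{-k}|v|$. The
image lies in $\ker D^*$, which has dimension $w$.
\end{pf}

\section{The multiresolution subspaces}

The next lemma turns a subspace that only roughly separates low
frequencies from high ones into a subspace that separates them
exactly.

\begin{lemma}\label{polish}
Let $g$ be a fast symmetric operator with $0\le g\le1$, and let
$P_U$ be fast. Suppose that, for a constant $a\in(0,1]$,
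\[
\la u,gu\ra\ge a|u|^2\quad(u\in U),\qquad
\la y,(1-g)y\ra\ge a|y|^2\quad(y\in U^\perp).
\]
Then the subspace $V=\{gx:\ (1-g)x\in U\}$ contains $\ker(1-g)$
and is orthogonal to $\ker g$. The projection $P_V$ is fast,
$\dim V=\dim U$, and
\[
|P_Uv|\ge\tfrac a4|v|\quad(v\in V),\qquad|P_Vu|\ge\tfrac a4|u|\quad(u\in U).
\]
\end{lemma}

\begin{pf}
The first assertion is clear. The subspace
$\Xi=\{x:(1-g)x\in U\}$ is the orthogonal complement of
$(1-g)U^\perp$, and $1-g$ is stable on $U^\perp$. Hence $P_\Xi$ is
fast and $\dim\Xi=\dim U$.

Let $x\in\Xi$, $u=(1-g)x$ and $v=gx$. Then
\[
|u|\,|P_Uv|\ge\la u,v\ra=\la x,g(1-g)x\ra\ge\la u,gu\ra\ge a|u|^2,
\]
so $|u|\le|P_Uv|/a$. Similarly,
$\la v,(1-g)v\ra\le\la u,v\ra\le|P_Uv|^2/a$. For $y=v-P_Uv$ this
gives
\[
\sqrt a\,|y|\le|(1-g)^{1/2}y|\le(a^{-1/2}+1)|P_Uv| .
\]
Since $x=u+P_Uv+y$, we conclude that $|v|\le|x|\le4|P_Uv|/a$.

Thus $g$ is stable on $\Xi$, so $P_V$ is fast and $\dim V=\dim U$.
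The map $P_U:V\to U$ is a bijection bounded below by $a/4$, and
therefore so is its adjoint $P_V:U\to V$.
\end{pf}

For a scale $q$, take $M$ from Lemma \ref{resolvent} and the
family $\cA$ from Theorem \ref{dich}. We keep the notation of
Section 3 and write $u_A=1_A/\sqrt{\mu(A)}$.

\begin{proposition}\label{scale}
There is an absolute constant $a\in(0,\alpha]$ with the following
property. In nearly linear time and with high probability, one can
construct an integer $s\ge0$, a fast isometry
$J:\R^\cA\oplus\R^s\to L^2(\mu,X)$ whose columns indexed by $\cA$
are the $u_A$, and a subspace $V$ with fast projection, such that

{\rm(a)} $E_L[0,aq]\subset V\subset E_L[0,100q]$;

{\rm(b)} if $U$ is the range of $J$, then $P_V:U\to V$ and
$P_U:V\to U$ are stable bijections;

{\rm(c)} with $k=\dim V=\#\cA+s$,
\[
s\le C\bigl(N_L(100q)-k+1\bigr),\qquad
N^\circ(0.9)\le C\bigl(k-N_L(aq)+1\bigr).
\]
\end{proposition}

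\begin{pf}
By estimating $\rho$ we either certify that $\rho<1$ and put
$s=0$, or certify that $\rho\ge1/2$ and choose an integer $s$ with
\[
(1-\alpha/6)\rho\le s\le(1-\alpha/10)\rho+1 .
\]
In both cases, by (\ref{slack}),
\begin{equation}\label{count}
N^\circ(\alpha)\le(1-\alpha/12)s,\qquad
s\le(1-\alpha/10)\rho+1,\qquad\rho\le2s+1 .
\end{equation}

If $s=0$, put $U=U_\cA$. Then $\cM(y)\ge\alpha|y|^2$ on $U^\perp$.
If $s\ge1$, let $G=G(n,s,s)$. We apply Lemma \ref{random} twice,
with $\delta=\alpha/12$ and $A_0=A_1=0$. The first application is
to $F_2G$. The second is to the restriction of $G^*$ to
$E^\circ[0,\alpha]$, if this space is nonzero; here $F$ is the
identity on $\R^s$. With probability at least $0.8$ both maps are
stable. In that case let $U$ be the sum of $U_\cA$ and the range
of $F_2G$, which lies in $H$. Lemma \ref{closure}(iii) gives $J$.

Let $y\in U^\perp$, so that $y\in H$ and $G^*F_2y=0$. Write
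$y=z+y'$ with $z\in E^\circ[0,\alpha]$ and
$y'\in E^\circ(\alpha,1]$. Since $F_2z=z$,
\[
c|z|\le|G^*z|=|G^*F_2y'|\le C|y'| .
\]
As $\cM(y)\ge\alpha|y'|^2$, we obtain
\begin{equation}\label{jackson}
\la y,M_qy\ra\ge\cM(y)\ge4a|y|^2\qquad(y\in U^\perp)
\end{equation}
for an absolute $a\le\alpha/4$. The power method certifies first
the stability of $F_2G$ and then (\ref{jackson}), after a decrease
of the constants. We resample $G$ until it does.

On the orthogonal sum $U_\cA\oplus E^\circ[0,0.95]$, which
contains $U$, formulas (\ref{sparse}), (\ref{wells}) and the
Cauchy--Schwarz inequality give
\begin{equation}\label{bernstein}
\la u,M_qu\ra\le1.01\,(2\theta+0.95)|u|^2\le0.97\,|u|^2 .
\end{equation}

Take a cutoff $\varphi$ equal to $1$ on $[0,a]$, to $1/2$ on
$[2a,0.98]$ and to $0$ on $[0.99,1]$. Put $g=\varphi(M_q)$. By
(\ref{bernstein}), $\la u,gu\ra\ge|u|^2/196\ge a|u|^2$ on $U$. By
(\ref{jackson}), $\la y,(1-g)y\ra\ge a|y|^2$ on $U^\perp$. Lemma
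\ref{polish} gives a subspace $V$ satisfying (b). It satisfies (a)
because $g=1$ on $E_L[0,aq]$ and $g=0$ on $E_L(100q,\infty)$.

By (\ref{bernstein}) and the minimax principle,
$N_L(100q)\ge\#\cA+\rho$. Hence, by (\ref{count}),
\[
N_L(100q)-k\ge\rho-s\ge\alpha\rho/10-1 .
\]
On $E_L[0,aq]$ we have $\cM(f)\le\alpha|f|^2$. Intersecting this
space with $H$ gives $N_L(aq)\le\#\cA+N^\circ(\alpha)$. Hence
\[
k-N_L(aq)\ge s-N^\circ(\alpha)\ge\alpha s/12 .
\]
Since $s\le\rho+1$ and $N^\circ(0.9)\le\rho\le2s+1$, this proves
(c).
\end{pf}

\section{The orthonormal basis in $L^2(\mu,X)$}

Put $R=100/a$. Apply Proposition \ref{scale} at two scales $q$ and
$q'=Rq$, and mark the objects of the second scale by a prime.
Since $100q=aq'$,
\[
V\subset E_L[0,100q]\subset V' .
\]
We need a fast basis of $W=V'\ominus V$, whose dimension is
$w=k'-k$. By part (c),
\begin{equation}\label{room}
s\le C(w+1),\qquad N'^{\,\circ}(0.9)\le C(w+1).
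\end{equation}
Lemma \ref{kernel} does not apply at once, since $w$ may be much
smaller than $k$. We show that in this situation most wells are
common to the two scales.

Call $A\in\cA$ and $A'\in\cA'$ {\it matched} if
$\la u_A,u_{A'}\ra^2\ge0.98$. A well has at most one partner, and
all matched pairs are found from the measures of the intersections
in nearly linear time. Since $M'\le M_{q'}\le M_q\le1.01M$, we
have
\begin{equation}\label{coarse}
\cM'(u)\le\la u,M_qu\ra\le3\theta|u|^2\qquad(u\in U_\cA).
\end{equation}

\begin{lemma}\label{match}
The number $p$ of matched pairs satisfies $k-p\le C(w+1)$.
\end{lemma}

\begin{pf}
Let $P'$ be the projection onto $E'^{\,\circ}[0,0.9]$. For
$A\in\cA$ put $y_A=P_{H'}u_A$. By (\ref{coarse}), and by
(\ref{wells}) for $\cA'$, we have $\cM'(y_A)\le10\theta$. Hence
\[
|y_A|^2\le|P'u_A|^2+12\theta .
\]
Since $\sum_A|P'u_A|^2\le N'^{\,\circ}(0.9)$, all but at most
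$200N'^{\,\circ}(0.9)$ wells $A$ satisfy $|y_A|^2\le0.01$. Call
these wells covered, and let $p_1$ be their number.

For a covered $A$,
\[
\sum_{A'\in\cA'}\frac{\mu(A\cap A')}{\mu(A)}\cdot\frac{\mu(A\cap A')}{\mu(A')}
=\sum_{A'\in\cA'}\la u_A,u_{A'}\ra^2\ge0.99 .
\]
The first factors have sum at most $1$. Say that $A$ owns $A'$ if
the second factor exceeds $1/2$. Each $A'$ has at most one owner,
and each covered $A$ owns at least one well. So at most
$\#\cA'-p_1$ covered wells own more than one.

Suppose that a covered $A$ owns only $A'$, and put
$z=\la u_A,u_{A'}\ra^2$. The first factor for $A'$ is at least
$z$, so $0.99\le z+(1-z)/2$. Thus $A$ and $A'$ are matched. It
follows that
\[
p\ge2p_1-\#\cA'\ge2\,\#\cA-\#\cA'-400N'^{\,\circ}(0.9).
\]
Now $k=\#\cA+s$ and $\#\cA'-\#\cA\le w+s$. Therefore
$k-p\le w+2s+400N'^{\,\circ}(0.9)$, and (\ref{room}) completes the
proof.
\end{pf}

\begin{lemma}\label{detail}
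A fast isometry from $\R^w$ onto $W$ can be constructed in nearly
linear time with high probability.
\end{lemma}

\begin{pf}
We may assume $w\ge1$. Consider the fast contraction
\[
S=J'^*P_{V'}J:\ \R^k\to\R^{k'} .
\]
It is stable, since by part (b) of Proposition \ref{scale}
\[
|Sx|=|P_{U'}P_{V'}Jx|\ge c|P_{V'}Jx|\ge c|P_VJx|\ge c^2|x| .
\]

Number the coordinates of $\R^k$ and $\R^{k'}$ so that the matched
pairs come first, in the same order. Let $\iota:\R^p\to\R^{k'}$ be
the inclusion, and let $S_1$ consist of the first $p$ columns of
$S$. For $x\in\R^p$ put $u=Jx$ and $u'=J'x$. A point of $X$ lies
in the support of at most two of the differences $u_A-u_{A'}$, and
each difference has squared norm at most $0.021$. Hence
$|u-u'|\le0.21|x|$. Since $V'\supset E_L[0,q]$, formula
(\ref{coarse}) gives $|u-P_{V'}u|^2\le6\theta|x|^2$. Therefore
\[
|S_1x-\iota x|=|J'^*(P_{V'}u-u')|\le|x|/2 .
\]

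The operator $\Lambda=1+(S_1-\iota)\iota^*$ satisfies
$\|\Lambda-1\|\le1/2$, so it has a fast stable inverse given by
the Neumann series. Since $\Lambda\iota=S_1$,
\[
\Lambda^{-1}S=\begin{pmatrix}1&D_1\\0&D\end{pmatrix},\qquad
D:\R^{b}\to\R^{b+w},\quad b=k-p .
\]
Applying this stable matrix to the vectors $(-D_1y,y)$ shows that
$D$ is stable. It is also fast, and $b\le Cw$ by Lemma
\ref{match}. Moreover,
\[
\ker S^*=(\Lambda^*)^{-1}(0\oplus\ker D^*).
\]
Lemma \ref{kernel} therefore gives a fast stable map from $\R^w$
onto $\ker S^*$.

Let $\xi\in\ker S^*$ and $v=P_{V'}J'\xi$. Then $|v|\ge c|\xi|$,
and $v\perp U$ because $J^*v=S^*\xi=0$. Hence
\[
c|P_Vv|\le|P_UP_Vv|=|P_U(1-P_V)v|\le|(1-P_V)v| .
\]
So the fast map $(1-P_V)P_{V'}J'$ is stable on $\ker S^*$, and it
takes values in $W$. The composition is a fast stable map from
$\R^w$ onto $W$. Lemma \ref{closure}(iii) turns it into an
isometry.
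\end{pf}

\begin{theorem}\label{main}
There is an absolute constant $R$ with the following property. Let
$L$ be a connected generator with $n$ points and $m$ edges, whose
point masses and nonzero conductances lie in
$[\omega^{-1},\omega]$. In $m\log^{O(1)}(n\omega)$ operations and
with high probability, one can construct numbers
$0=d_1<d_2\le\dots\le d_n$ and a fast orthogonal map
$Q:\R^n\to L^2(\mu,X)$ whose columns $\psi_i$ satisfy
\[
\psi_i\in E_L[d_i/R,\,Rd_i],\qquad i=1,\dots,n .
\]
For every nondecreasing function $\varphi\ge0$ and every $f$,
\begin{equation}\label{calc}
\frac12\sum_i\varphi(d_i/R)\la f,\psi_i\ra^2\le\la f,\varphi(L)f\ra
\le2\sum_i\varphi(Rd_i)\la f,\psi_i\ra^2 .
\end{equation}
For nonincreasing $\varphi\ge0$ the same holds with $R$ and $1/R$
interchanged. In particular, (\ref{equiv}) holds with $C=2R$.
\end{theorem}

\begin{pf}
Put $q_j=R^j(n\omega)^{-2}/200$ and $t_j=aq_j$. Let $j_*=O(\ell)$
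be the first index with $t_{j_*}\ge(n\omega)^2$. Proposition
\ref{scale} at the scales $q_0,\dots,q_{j_*}$ gives subspaces
$V_j$ with
\begin{equation}\label{sandwich}
E_L[0,t_j]\subset V_j\subset E_L[0,t_{j+1}] .
\end{equation}
They increase from the constants to the whole space. Let $\psi_1$
be the normalized constant. For $0\le j<j_*$ take the basis of
$W_j=V_{j+1}\ominus V_j$ given by Lemma \ref{detail}, and put
$d_i=t_{j+1}$ for all its vectors. The map $Q$ is assembled from
$O(\ell)$ fast isometries, so it is fast. By (\ref{sandwich}),
$W_j\subset E_L(t_j,t_{j+2}]$, which is the required band.

In proving (\ref{calc}) we may assume that $f$ has zero mean. Let
$f_j$ be its projection onto $W_j$, and $g_j$ its projection onto
$E_L(t_j,t_{j+1}]$. By (\ref{sandwich}) the latter space lies in
$W_{j-1}\oplus W_j$, where spaces with indices out of range are
zero. The two inclusions give
\[
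|g_j|^2\le|f_{j-1}|^2+|f_j|^2,\qquad|f_j|^2\le|g_j|^2+|g_{j+1}|^2 .
\]
For nondecreasing $\varphi$ it follows that
\begin{align*}
\la f,\varphi(L)f\ra&\le\sum_j\varphi(t_{j+1})|g_j|^2\le2\sum_j\varphi(t_{j+2})|f_j|^2,\\
\sum_j\varphi(t_j)|f_j|^2&\le2\sum_j\varphi(t_j)|g_j|^2\le2\la f,\varphi(L)f\ra .
\end{align*}
This is (\ref{calc}). For nonincreasing $\varphi$ the same
argument applies with the opposite endpoints of the intervals.
\end{pf}

Thus a single basis describes the Sobolev norms of all orders, the
resolvents, and the semigroup $e^{-tL}$ at all times. Formula
(\ref{sandwich}) also yields the following.

\begin{corollary}
The $i$--th eigenvalue of $L$ lies in $[d_i/R,Rd_i]$. For every
$t>0$ there is a known index $k$ such that
\[
E_L[0,t]\subset\operatorname{span}(\psi_1,\dots,\psi_k)\subset E_L[0,R^2t].
\]
\end{corollary}

In particular, below a spectral gap of ratio greater than $R^2$ we
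obtain an exact orthonormal basis of the spectral subspace. The
cost of finding and using it does not depend on the dimension of
that subspace.

\section{Relation to ultrametric wavelets}

We recall the result of \cite{KK} for a finite rooted tree. Let
$\tilde X$ be the set of leaves. An inner vertex $I$ has $p_I\ge2$
children, and $D_I$ is the ball formed by the leaves below $I$.
The probability measure $\tilde\mu$ divides the mass of each ball
equally among the children. Let $T$ be the operator (\ref{gen})
whose kernel equals $T^{(I)}\ge0$ when $D_I$ is the smallest ball
containing both points. Each $I$ carries $p_I-1$ ultrametric
wavelets. They are supported in $D_I$, and on the children of $I$
they are proportional to the nontrivial characters of
$\mathbb Z/p_I\mathbb Z$. Together with the constant they form an
orthonormal eigenbasis of $T$, with eigenvalues
\begin{equation}\label{kk}
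\lambda_I=T^{(I)}\tilde\mu(D_I)+\sum_{J>I}T^{(J)}\tilde\mu(D_J)(1-p_J^{-1}),
\end{equation}
where $J$ runs over the ancestors of $I$. Theorem \ref{main} can
be restated as a universality property of these operators.

\begin{proposition}\label{univ}
For every $L$ as in Theorem \ref{main} one can construct, in
nearly linear time and with high probability, an ultrametric
pseudodifferential operator $T$ on a space $\tilde X$ of $n$
points, and a fast unitary map $\mathcal U$ between the complex
spaces $L^2(\mu,X)$ and $L^2(\tilde\mu,\tilde X)$, such that
\[
(2R)^{-1}T\le\mathcal UL\,\mathcal U^*\le2R\,T .
\]
\end{proposition}

\begin{pf}
Let $b_1<\dots<b_k$ be the distinct nonzero $d_i$, with
multiplicities $w_1,\dots,w_k$. Take a chain of inner vertices
$I_1>\dots>I_k$, and attach leaves so that $I_j$ has $w_j+1$
children. There are $n$ leaves. By (\ref{kk}),
\[
\lambda_{I_1}=T^{(I_1)},\qquad
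\lambda_{I_{j+1}}-\lambda_{I_j}=\bigl(T^{(I_{j+1})}-T^{(I_j)}\bigr)\tilde\mu(D_{I_{j+1}}).
\]
So there are positive coefficients with $\lambda_{I_j}=b_j$. Let
$\mathcal U$ send $\psi_1$ to the constant, and the $\psi_i$ with
$d_i=b_j$ to the wavelets of $I_j$. It is the composition of $Q^*$
with wavelet synthesis, which takes one discrete Fourier transform
for each $I_j$. The inequalities are those of (\ref{equiv}).
\end{pf}

\noindent{\bf Remark}\qquad The change of variable cannot be
omitted, that is, one cannot in general take $T$ on $X$ itself.
Let $L$ be the Laplacian of a cycle of $n$ points with unit
weights. Its first nonzero eigenvalue has order $n^{-2}$. For any
tree with leaves $X$, the wavelet space of a vertex contains a
function that is a positive constant on one child, a negative
constant on another, and zero elsewhere. Such a function satisfies
$\la f,Lf\ra\ge\max f^2\ge|f|^2/n$. Choosing the vertex with the
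smallest eigenvalue, we see that $C^{-1}T\le L\le CT$ forces
$C\ge c\sqrt n$.

\end{document}
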